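\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\td}{\mathbb{T}^d}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\pO}{\partial\Omega}
\newcommand{\wn}{\widetilde{n}}
\newcommand{\hA}{\widehat{A}}
\newcommand{\ha}{\widehat{a}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Dv}{Div}

\begin{document}

\title{\bf Sharp Convergence Rates for Boundary Layers\\ in Periodic Homogenization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study elliptic systems with rapidly oscillating periodic coefficients, subject to oscillating Neumann data of first order or to oscillating Dirichlet data. In an arbitrary smooth domain we show that the homogenization error in $L^p$, $1<p<\infty$, is controlled without loss by the harmonic extensions of plane waves. In strictly convex domains this gives the exact rate for every $p$ and every dimension. In $L^2$ the rate is $\e^{1/2}$ for $d\ge3$ and $\e^{1/2}|\ln\e|^{1/2}$ for $d=2$. We also obtain the sharp $L^2$ rate in domains of finite type, and prove that the homogenized boundary data are Lipschitz but in general not $C^1$.
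\end{abstract}

\section{Introduction}

In this paper we determine the rate of homogenization for the Neumann problem
\begin{equation}\label{NP}
\left\{
\aligned
&\cL_\e(u_\e)=0 &\quad&\text{in }\Omega,\\
&\frac{\partial u_\e}{\partial\nu_\e}=T_{ij}\cdot\nabla_x\{g_{ij}(x,x/\e)\}+g_0(x,x/\e)-\gamma_\e &&\text{on }\pO,
\endaligned\right.
\end{equation}
and for the Dirichlet problem
\begin{equation}\label{DP}
\cL_\e(u_\e)=0\quad\text{in }\Omega,\qquad u_\e=f(x,x/\e)\quad\text{on }\pO.
\end{equation}
Here $\cL_\e=-\dv(A(x/\e)\nabla)$, $0<\e<1$, $n$ is the outward unit normal, $\partial u/\partial\nu_\e=n\cdot A(x/\e)\nabla u$, and $T_{ij}=n_ie_j-n_je_i$. The constant $\gamma_\e=\fint_{\pO}g_0(x,x/\e)\,d\sigma$ makes \eqref{NP} solvable.

Our standing assumptions are as follows. The domain $\Omega\subset\R^d$, $d\ge2$, is bounded and smooth. The data $g_{ij}$, $g_0$, $f$ belong to $C^\infty(\R^d\times\td;\R^m)$. The coefficients $A=(a_{ij}^{\alpha\beta})$ are real, belong to $C^\infty(\td)$, and satisfy
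\begin{equation}\label{ell}
\mu|\zeta|^2\le a_{ij}^{\alpha\beta}(y)\zeta_i^\alpha\zeta_j^\beta\le\mu^{-1}|\zeta|^2\qquad\text{for }\zeta\in\R^{m\times d},
\end{equation}
where $\mu>0$. No symmetry is required. The homogenized problems are
\begin{equation}\label{NPh}
\cL_0(u_0)=0\quad\text{in }\Omega,\qquad
\frac{\partial u_0}{\partial\nu_0}=T_{ij}\cdot\nabla\overline g_{ij}+\langle g_0\rangle-\gamma_0\quad\text{on }\pO,
\end{equation}
and
\begin{equation}\label{DPh}
\cL_0(u_0)=0\quad\text{in }\Omega,\qquad u_0=\overline f\quad\text{on }\pO,
\end{equation}
where $\cL_0=-\dv(\hA\nabla)$ is the usual homogenized operator, $\langle\cdot\rangle$ is the mean over $\td$, and $\gamma_0=\fint_{\pO}\langle g_0\rangle$. The functions $\overline g_{ij}$ and $\overline f$ are defined in \eqref{hdata}. Solutions of \eqref{NP} and \eqref{NPh} are normalized to have mean zero in $\Omega$. In the theorems below, $(u_\e,u_0)$ is either the pair of solutions of \eqref{NP}, \eqref{NPh} or the pair of solutions of \eqref{DP}, \eqref{DPh}.

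We call $\Omega$ strictly convex if all principal curvatures of $\pO$ are positive. Set
\begin{equation}\label{omega}
\omega_p(\e)=\begin{cases}
\e^{1/p}&\text{if } d\ge3,\ 1<p<\infty,\\
\e^{1/2}&\text{if } d=2,\ 1<p<2,\\
\big(\e\ln(2/\e)\big)^{1/p}&\text{if } d=2,\ 2\le p<\infty.
\end{cases}
\end{equation}

\begin{theorem}\label{thm1}
Let $\Omega$ be strictly convex, $d\ge2$ and $1<p<\infty$. Then
\begin{equation}\label{rate}
\|u_\e-u_0\|_{L^p(\Omega)}\le C\,\omega_p(\e),
\end{equation}
where $C$ depends only on $p$, $A$, $\Omega$ and the data. For each such $\Omega$, each $p$ and each of the two boundary conditions, there are a system and data for which $\|u_\e-u_0\|_{L^p(\Omega)}\ge c\,\omega_p(\e)$ for all small $\e$.
\end{theorem}

\begin{theorem}\label{thm2}
Let $g=\{g_{ij}\}$ and $\overline g=\{\overline g_{ij}\}$. In every bounded smooth domain,
\begin{equation}\label{Lipg}
\|\overline g\|_{W^{1,\infty}(\pO)}\le C\Big(\int_{\td}\|g(\cdot,y)\|^2_{C^1(\pO)}\,dy\Big)^{1/2},
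\end{equation}
where $C$ depends only on $A$ and $\Omega$. The same estimate holds for $\overline f$ in terms of $f$. For every $d\ge2$ there are a scalar equation in the unit ball and data for which $\overline f\notin C^1(\pO)$ and $T_{ij}\cdot\nabla\overline g_{ij}$ has no continuous representative.
\end{theorem}

The homogenization of \eqref{DP} in strictly convex domains was established by G\'erard-Varet and Masmoudi \cite{GM}. Armstrong, Kuusi, Mourrat and Prange \cite{AKMP} obtained the $L^2$ rate $O(\e^{1/2-\sigma})$, for any $\sigma>0$, when $d\ge4$. The Neumann problem \eqref{NP} was first treated by Shen and Zhuge \cite{SZ1}, who proved the rate $O(\e^{1/2-\sigma})$ for $d\ge3$. They also obtained $O(\e^{1/2-\sigma})$ for \eqref{DP} when $d=3$, and $O(\e^{1/4-\sigma})$ when $d=2$. Theorem \ref{thm1} removes the loss $\sigma$, covers the planar Neumann problem, and gives the exact rate for $p\ne2$. It also shows that the exponent $1/4$ in the plane, which has been regarded as optimal, can be doubled up to a logarithm. For non-oscillating operators, Aleksanyan, Shahgholian and Sj\"olin \cite{ASS} proved the $L^p$ rates $\e^{1/(2p)}$, $(\e|\ln\e|)^{1/p}$ and $\e^{1/p}$ for \eqref{DP} with $d=2$, $d=3$ and $d\ge4$, respectively, and showed that the last one is sharp. Thus for $d=2,3$, estimate \eqref{rate} improves their bounds even for constant coefficients.

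The homogenized data were shown to lie in $W^{1,q}(\pO)$ for $q<d-1$ in \cite{SZ1}, and for all $q<\infty$ in \cite{SZ2}. A different proof of H\"older continuity is due to Feldman and Zhang \cite{FZ}. Theorem \ref{thm2} gives the endpoint $q=\infty$ and shows that it cannot be improved to $C^1$.

Without convexity the convergence may be arbitrarily slow \cite{Al}, and it may fail if $\pO$ has a flat piece with a rational normal. The next theorem, from which Theorem \ref{thm1} will be deduced, says that the geometry enters in the same way as it does for the Laplacian. For $\lambda\in\R^d$, let $H_\lambda$ be the harmonic function in $\Omega$ with boundary values $\psi_\lambda(x)=e^{2\pi i\lambda\cdot x}$, and let
$$
\cH_p(\lambda)=\|H_\lambda\|_{L^p(\Omega)}.
$$

\begin{theorem}\label{thm3}
Let $\Omega$ be any bounded smooth domain, $1<p<\infty$ and $N>d$. Then
\begin{equation}\label{transfer}
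\|u_\e-u_0\|_{L^p(\Omega)}\le C\sum_{\xi\in\Z^d\setminus\{0\}}|\xi|^{-N}\,\cH_p(\xi/\e),
\end{equation}
where $C$ depends only on $p$, $N$, $A$, $\Omega$ and the data. Conversely, for each $\xi\in\Z^d\setminus\{0\}$ and each of the two boundary conditions, there are data for a decoupled system of Laplace equations such that $\|u_\e-u_0\|_{L^p(\Omega)}\ge c\,\cH_p(\xi/\e)$ for all $\e\in(0,1)$.
\end{theorem}

We say that $\Omega$ is of type $k\ge2$ if, at each point of $\pO$, the function that describes $\pO$ as a graph over the tangent plane has a nonzero derivative of some order between $2$ and $k$.

\begin{theorem}\label{thm4}
If $\Omega$ is of type $k$, then
\begin{equation}\label{type}
\|u_\e-u_0\|_{L^2(\Omega)}\le C\e^{1/k}\big(\ln(2/\e)\big)^{1/2}.
\end{equation}
More generally, if $\{x\in\pO: n(x)\in\R\Z^d\}$ has surface measure zero, then $\|u_\e-u_0\|_{L^p(\Omega)}\to0$ for every $p<\infty$.
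\end{theorem}

The Dirichlet problem in domains of type $k$ was studied by Zhuge \cite{Z}, who obtained an $L^2$ rate with an exponent smaller than $1/(2(k-1))$. The bound \eqref{type} is attained, including the logarithm (Remark \ref{rem-type}). We do not consider the endpoint $p=1$ or rough coefficients.

We next explain the proofs and the plan of the paper. As in \cite{GM,AKMP,SZ1}, the solution is compared near a boundary point with a solution in a half-space, lifted to $\td\times\R_+$. The lifting is due to G\'erard-Varet and Masmoudi. We use it in sheared coordinates, in which the coefficients do not depend on the depth; this form appears in Moskow's recent work \cite{Mo}. The main new estimate, proved in Section 3, is that the gradient of the lifted solution is integrable in the depth variable, \emph{uniformly over all normals}. No Diophantine condition is used. The reason is that slowly decaying Fourier modes are governed by the homogenized operator, a phenomenon seen near rational directions in \cite{FZ}. In Section 4 this estimate and Green's identity give Theorem \ref{thm2}.

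In Section 5 we approximate $\e\nabla u_\e$ at every point of $\pO$. We insert the true distance to $\pO$ into the lifted solution and into a potential for its flux, which makes convexity unnecessary. Section 6 contains the estimates of $\cH_p$. In Section 7 we conclude by duality, using a form of the classical flux corrector identity recalled in Section 2. This replaces the kernel expansions of \cite{KLS2} and the boundary decompositions used in \cite{AKMP,SZ1}. Duality was used for oscillating Robin problems in \cite{GZ}.

Repeated indices are summed. The constants $C$ and $c$ never depend on $\e$, on a Fourier frequency, or on the normal of a half-space.

\section{Preliminaries}

We regard each $a_{ij}$ as an $m\times m$ matrix. For $X=(X_1,\dots,X_d)$ with entries in $\R^m$ we write $(AX)_i=a_{ij}X_j$. The adjoint coefficients are $a^*_{ij}=a_{ji}^T$. Recall that $\hA$ satisfies the lower bound in \eqref{ell} and that $\widehat{A^*}=\hA^*$. For a unit vector $n$ we put
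$$
\Pi=I-n\otimes n,\qquad a_n=n_in_ja_{ij},\qquad \ha_n=n_in_j\ha_{ij}.
$$
The last two matrices have bounded inverses. For a skew array $S=(S_{ij})$, let $(Sn)_i=S_{ij}n_j$ and $(\dv S)_i=\partial_jS_{ij}$. We also write $(a\wedge b)_{ij}=a_ib_j-a_jb_i$. Dot products of complex vectors are bilinear.

Let $G_{ij}=g_{ij}-g_{ji}$. For smooth functions of $x$ we have $T_{ij}\cdot\nabla g_{ij}=n\cdot\dv G$, and the divergence theorem gives
\begin{equation}\label{parts}
\int_{\pO}(T_{ij}\cdot\nabla g_{ij})\cdot\varphi\,d\sigma=\int_\Omega\dv G\cdot\nabla\varphi\,dx=\int_{\pO}Gn\cdot\nabla\varphi\,d\sigma.
\end{equation}
By approximation, the first and last terms are also equal for Lipschitz $g$.

\begin{lemma}\label{lem-id}
There are smooth periodic matrices $c_{\ell ki}$, depending only on $A$, such that every smooth field $X$ with $\partial_iX_j=\partial_jX_i$ and $\dv(AX)=0$ satisfies
\begin{equation}\label{id}
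(\hA X-AX)_k=\partial_\ell(c_{\ell ki}X_i).
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi_k^*$ be the matrix correctors for $A^*$. There are smooth periodic flux correctors $\phi_{\ell ik}=-\phi_{i\ell k}$ with
$a^*_{ik}+a^*_{ij}\partial_j\chi^*_k-\ha^*_{ik}=\partial_\ell\phi_{\ell ik}$ (see \cite{Sh}). Transposing and applying the result to $X_i$, we get
$$
(AX)_k+(\partial_j\chi_k^*)^T(AX)_j-(\hA X)_k=(\partial_\ell\phi_{\ell ik})^TX_i.
$$
By the two conditions on $X$, the second term on the left is $\partial_\ell((\chi_k^*)^Ta_{\ell i}X_i)$ and the right side is $\partial_\ell(\phi_{\ell ik}^TX_i)$. Take $c_{\ell ki}=(\chi_k^*)^Ta_{\ell i}-\phi_{\ell ik}^T$.
\end{proof}

We will use the uniform Lipschitz estimate in the following form. Let $x\in\overline\Omega$ and $0<r\le\operatorname{diam}\Omega$. If $\cL_\e(u)=0$ in $B(x,r)\cap\Omega$, and either $u=0$ or $\partial u/\partial\nu_\e=0$ on $B(x,r)\cap\pO$, then
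\begin{equation}\label{Lip}
|\nabla u(x)|\le C\Big(\fint_{B(x,r)\cap\Omega}|\nabla u|^2\Big)^{1/2}.
\end{equation}
The interior and Dirichlet cases are due to Avellaneda and Lin \cite{AL}. The Neumann case is due to Kenig, Lin and Shen \cite{KLS1} and, without symmetry, to Armstrong and Shen \cite{AS}; see also \cite{Sh}. The same estimate holds for $\cL_\e^*$.

\begin{lemma}\label{lem-pt}
Let $0<\alpha<1$ and $E\in C^\alpha(\overline\Omega)$. Let $\mathcal V$ be $H^1(\Omega;\R^m)$ or $H^1_0(\Omega;\R^m)$, and suppose that $w\in\mathcal V$ satisfies
\begin{equation}\label{weakE}
\int_\Omega A(x/\e)\nabla w\cdot\nabla\varphi=\int_\Omega E\cdot\nabla\varphi\qquad\text{for all }\varphi\in\mathcal V.
\end{equation}
Then, for $x_0\in\overline\Omega$ and $U=B(x_0,2\e)\cap\Omega$,
$$
|\nabla w(x_0)|\le C\int_\Omega\frac{|E(x)|\,dx}{(\e+|x-x_0|)^d}+C\|E\|_{L^\infty(U)}+C\e^\alpha[E]_{C^\alpha(U)}.
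$$
\end{lemma}

\begin{proof}
Let $\eta\in C_0^\infty(B(x_0,2\e))$ be a standard cut-off equal to $1$ on $B(x_0,\e)$. Put $E_0=\eta E$. For $j\ge1$, let $E_j$ be the restriction of $(1-\eta)E$ to $\{2^{j-1}\e\le|x-x_0|<2^j\e\}$. Let $w_j$ solve \eqref{weakE} with $E_j$. The energy estimate and the Schauder estimate at scale $\e$ bound $|\nabla w_0(x_0)|$ by the last two terms.

For $j\ge1$ and $r=2^{j-1}\e$, estimate \eqref{Lip} gives
$$
|\nabla w_j(x_0)|\le Cr^{-d/2}\|\nabla w_j\|_{L^2(B(x_0,r/2)\cap\Omega)}.
$$
Let $F$ be a field of unit $L^2$ norm supported in $B(x_0,r/2)\cap\Omega$, and let $z$ solve the adjoint of \eqref{weakE} with $F$ in place of $E$. Then $\|\nabla z\|_{L^2(\Omega)}\le C$, so that $|\nabla z|\le Cr^{-d/2}$ outside $B(x_0,r)$ by \eqref{Lip}. Since $\int\nabla w_j\cdot F=\int E_j\cdot\nabla z$, we obtain $|\nabla w_j(x_0)|\le Cr^{-d}\|E_j\|_{L^1}$. Now sum over $j$.
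\end{proof}

Finally, we fix a smooth function $\zeta$ on $[0,\infty)$ with $\zeta=1$ near $0$ and $\zeta=0$ on $[1,\infty)$. We also fix $\delta\in C^\infty(\overline\Omega)$, positive in $\Omega$ and equal to $\operatorname{dist}(x,\pO)$ near $\pO$.

\section{Boundary value problems in a half-space}

Let $n$ be any unit vector. On $\td\times\R_+$, with variables $(\theta,t)$, define
$$
D=D^n=\nabla_\theta-n\,\partial_t,\qquad(\Dv S)_i=D_jS_{ij}.
$$
Thus $DV$ is the gradient of $y\mapsto V(y,-y\cdot n)$. We consider the system $D\cdot A(\theta)DV=0$ with one of the conditions
$$
\text{(D)}\quad V=f,\qquad\qquad\text{(N)}\quad n\cdot ADV=n\cdot\dv G\qquad\qquad\text{at }t=0.
$$
Here $f(\theta)$ and the skew array $G(\theta)$ are smooth. We write $h$ for $f$ or $G$, and $\|\cdot\|_s$ for the norm of $H^s(\td)$, $s\in\R$. For $N>d$ let
\begin{equation}\label{Lambda}
\Lambda_N(t)=\frac{\ln(2+t)}{1+t}+\sum_{\xi\in\Z^d\setminus\{0\}}|\xi|^{-N}e^{-c_0|\Pi\xi|t},
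\end{equation}
where $c_0\in(0,1)$ is a small constant depending only on $d$, $m$, $\mu$ and $\|A\|_\infty$.

\begin{theorem}\label{thm-half}
For each of (D) and (N) there are a smooth solution $V$ and a smooth skew array $S$, both linear in $h$, with the following properties. The field $X=DV$ satisfies $AX=\Dv S$. In case (N), $Sn=Gn$ at $t=0$. For all $s\in\R$, $j\ge0$, $N>d$ and $t\ge0$,
\begin{align}
\|\partial_t^jV(t)\|_s+\|\partial_t^jS(t)\|_s&\le C\|h\|_{s+s_0},\label{h1}\\
\int_t^\infty\|X(t')\|_s\,dt'+\|\partial_tV(t)\|_s+\|\partial_tS(t)\|_s&\le C\Lambda_N(t)\|h\|_{s+s_0}.\label{h2}
\end{align}
Here $s_0$ depends only on $d$, $j$ and $N$. The constant $C$ depends only on $d$, $m$, $\mu$, $s$, $j$, $N$ and some $C^k$ norm of $A$.
\end{theorem}

In what follows $s_0$ may increase from line to line, but it never depends on $s$. We expand functions on $\td\times\R_+$ as
$$
F(\theta,t)=\sum_{\xi\in\Z^d}F_\xi(t)\,e^{2\pi i\xi\cdot(\theta+tn)}.
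$$
On the coefficient $F_\xi$ the operator $D$ acts as
$$
\cD=i\tau-n\,\partial_t,\qquad\text{where }\tau=2\pi\Pi\xi.
$$
Note that $|\cD v|^2=|\tau|^2|v|^2+|v'|^2$. We first treat a single mode.

\begin{lemma}\label{lem-ode}
Let $\tau\ne0$ be orthogonal to $n$. Suppose that $v$, $y=(y_k)$ and $q=(q_{\ell k})$ belong to $H^2(\R_+)$ and satisfy
$$
(\hA\cD v)_k=y_k+\cD_\ell q_{\ell k},\qquad\cD\cdot y=0.
$$
Suppose also that $v(0)=v_*$ or $n\cdot y(0)=|\tau|v_*$. Then $v=\overline v+z$, where
\begin{align}
|\overline v(t)|&\le C(|v_*|+\|q\|_\infty)e^{-c|\tau|t},\qquad
|\cD\overline v(t)|\le C(|v_*|+\|q\|_\infty)|\tau|e^{-c|\tau|t},\label{o1}\\
|z(t)|&\le C|q(t)|+C\int_0^\infty|\tau|e^{-c|\tau||t-t'|}|q(t')|\,dt'.\label{o2}
\end{align}
\end{lemma}

\begin{proof}
By scaling we may assume that $|\tau|=1$. We have $\cD\cdot\hA\cD v=\cD_k\cD_\ell q_{\ell k}$. Let $\eta=\tau-\rho n$ and $L(\rho)=\ha_{ij}\eta_i\eta_j$. For real $\rho$, the Hermitian part of $L(\rho)$ is at least $\mu(1+\rho^2)$. Hence, for suitable $c$ and $C_1$, the bound $|L(\rho)^{-1}|\le C(1+|\rho|)^{-2}$ holds whenever $|\operatorname{Im}\rho|\le c$ or $|\rho|\ge C_1$.

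The rational function $L(\rho)^{-1}\eta_k\eta_\ell-\ha_n^{-1}n_kn_\ell$ vanishes at infinity. By contour integration, its inverse Fourier transform $K_{\ell k}$ satisfies $|K(t)|+|K'(t)|\le Ce^{-c|t|}$ for $t\ne0$. Extend $q$ by zero and set
$$
z=\ha_n^{-1}n_kn_\ell q_{\ell k}+K_{\ell k}*q_{\ell k}.
$$
Then \eqref{o2} holds, $|(K*q)'|\le C\|q\|_\infty$, and $\overline v=v-z\in L^2(\R_+)$ solves $\cD\cdot\hA\cD\overline v=0$. The location of the characteristic roots gives
\begin{equation}\label{o3}
|\overline v(t)|+|\overline v'(t)|\le Ce^{-ct}\|\overline v\|_{H^1(\R_+)}.
\end{equation}

If $v(0)=v_*$, then $|\overline v(0)|\le C(|v_*|+\|q\|_\infty)$. In the other case the same bound holds for
$$
n\cdot\hA\cD\overline v(0)=v_*+n_k\cD_\ell q_{\ell k}(0)-n\cdot\hA\cD z(0),
$$
because the two terms containing $q'(0)$ cancel. The energy inequality
$\mu\|\overline v\|_{H^1}^2\le|\overline v(0)|\,|n\cdot\hA\cD\overline v(0)|$ and \eqref{o3} now give \eqref{o1}.
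\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm-half}]
\emph{Step 1: energy estimates.}
Let $\mathcal X$ be the closure in $L^2(\td\times\R_+)$ of the fields $D\varphi$, where $\varphi$ is smooth and has compact support in $\td\times(0,\infty)$ in case (D), and in $\td\times[0,\infty)$ in case (N). By the Lax--Milgram theorem there is a unique $X$ such that
\begin{equation}\label{var}
\aligned
&\text{(D)}\qquad X\in D(\zeta f)+\mathcal X,&\quad&AX\perp\mathcal X;\\
&\text{(N)}\qquad X\in\mathcal X,&&AX-\Dv(\zeta G)\perp\mathcal X.
\endaligned
\end{equation}

Given $s\in\R$, let $J$ be the Fourier multiplier in $\theta$ with symbol $J(\xi)=(1+\kappa^2|\xi|^2)^{s/2}$, where $0<\kappa<1$. Since
$|J(\xi)/J(\xi')-1|\le C_s\kappa(1+|\xi-\xi'|)^{|s|+1}$ and $A$ is smooth, the operator $JAJ^{-1}-A$ has norm at most $C\kappa$ on $L^2(\td)$. Fix $\kappa$ so that this norm is at most $\mu/2$. Then $JAJ^{-1}$ is bounded and coercive. Moreover, $J$ commutes with $D$ and maps the test functions onto themselves. By uniqueness, $JX$ is the solution of \eqref{var} with $JAJ^{-1}$ and $Jh$ in place of $A$ and $h$. Therefore
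\begin{equation}\label{energy}
\|X\|_{L^2(\R_+;H^s)}\le C\|h\|_{s+1}.
\end{equation}

Put $Y=AX$. Then $D_iX_j=D_jX_i$ and $D\cdot Y=0$. The first equation expresses $\Pi\partial_tX$ through $\nabla_\theta X$. The second then expresses $a_n\partial_t(n\cdot X)$ through $X$ and $\nabla_\theta X$. Thus
\begin{equation}\label{dt}
\|\partial_t^jX(t)\|_s\le C\|X(t)\|_{s+j}.
\end{equation}
It follows that $X$ is smooth, $\|X(t)\|_s\le C\|h\|_{s+2}$, and $\|X(t)\|_s\to0$ as $t\to\infty$. In case (N) we have $n\cdot Y=n\cdot\dv G$ at $t=0$.

\medskip
\emph{Step 2: construction of $V$.}
Let $Q_{\ell k}=c_{\ell ki}X_i$. The proof of Lemma \ref{lem-id} applies with $D$ in place of $\nabla$, so that
\begin{equation}\label{idD}
(\hA X-Y)_k=D_\ell Q_{\ell k}.
\end{equation}
If $\tau\ne0$, the definition of $\mathcal X$ shows that $X_\xi=\cD v_\xi$ with $v_\xi\in H^1(\R_+)$, and that $v_\xi(0)=f_\xi$ in case (D). In case (N), $n\cdot Y_\xi(0)=in_j\tau_k(G_{jk})_\xi$. Hence Lemma \ref{lem-ode} applies with $q=Q_\xi$ and $|v_*|\le C|h_\xi|$.

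If $\tau=0$, then $\Pi X_\xi=0$. Also $n\cdot Y_\xi$ is constant, and so it is zero. By \eqref{idD}, $X_\xi=\cD z_\xi$ with $z_\xi=\ha_n^{-1}n_kn_\ell(Q_{\ell k})_\xi$. We put $v_\xi=\overline v_\xi+z_\xi$, where the constant $\overline v_\xi$ is $f_\xi-z_\xi(0)$ in case (D) and $0$ in case (N). Then \eqref{o1} and \eqref{o2} hold in this case too.

Let $V$ and $\overline V$ have the coefficients $v_\xi$ and $\overline v_\xi$. For every $s$,
$$
|h_\xi|+\|Q_\xi\|_\infty\le C(1+|\xi|)^{-s}\|h\|_{s+2}.
$$
Using this with a larger $s$ to sum over $\xi$, we obtain $\|V(t)\|_s\le C\|h\|_{s+s_0}$ and
\begin{equation}\label{DVbar}
\|D\overline V(t)\|_s\le C\|h\|_{s+s_0}\sum_{\xi\ne0}|\xi|^{-N}|\tau|e^{-c|\tau|t}.
\end{equation}
Since $DV=X$, we have $\partial_tV=n\cdot\nabla_\theta V-n\cdot X$. With \eqref{dt} this proves \eqref{h1} for $V$.

\medskip
\emph{Step 3: decay.}
Let $W$ be smooth, and let $\eta(t)$ be a cut-off equal to $1$ on $(R,2R)$ and supported in $I_R=(R/2,4R)$. Testing $D\cdot(JAJ^{-1})DJV=0$ with $\eta^2J(V-W)$ gives the Caccioppoli inequality
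\begin{equation}\label{cacc}
\|X\|_{L^2(R,2R;H^s)}\le CR^{-1}\|V-W\|_{L^2(I_R;H^s)}+C\|DW\|_{L^2(I_R;H^s)}.
\end{equation}
First take $W=0$ and sum over dyadic intervals. Together with \eqref{energy}, this gives, for all $R>0$,
$$
\|X\|_{L^2(R,\infty;H^s)}\le CR^{-1/2}\|h\|_{s+s_0},\qquad\int_0^R\|X\|_s\,dt\le C\ln(2+R)\|h\|_{s+s_0}.
$$
The same bounds hold for $Q$.

Split the integral in \eqref{o2} at $t'=R/2$. For $t\ge R$ and $t'\le R/2$ its kernel is at most $C/t$. For the other part we use Young's inequality. Thus
$$
\|z_\xi\|_{L^2(R,\infty)}\le C\|Q_\xi\|_{L^2(R/2,\infty)}+CR^{-1/2}\|Q_\xi\|_{L^1(0,R/2)},
$$
and therefore
$$
\|V-\overline V\|_{L^2(R,\infty;H^s)}\le CR^{-1/2}\ln(2+R)\|h\|_{s+s_0}.
$$
Now take $W=\overline V$ in \eqref{cacc}. By \eqref{DVbar} and the Cauchy--Schwarz inequality,
$$
\int_R^{2R}\|X\|_s\,dt\le C\|h\|_{s+s_0}\Big\{\frac{\ln(2+R)}{R}+\sum_{\xi\ne0}|\xi|^{-N}R|\tau|e^{-c|\tau|R/2}\Big\}.
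$$
Summing over $R=t,2t,4t,\dots$ proves the bound for $X$ in \eqref{h2} when $t\ge1$. For $t<1$ we also use \eqref{energy}. By \eqref{dt} it follows that
\begin{equation}\label{Xpt}
\|X(t)\|_s\le\int_t^\infty\|\partial_tX\|_s\le C\Lambda_N(t)\|h\|_{s+s_0}.
\end{equation}

If $\tau\ne0$, then $v_\xi(t)=\int_t^\infty n\cdot X_\xi$. If $\tau=0$ and $\xi\ne0$, then $1\le|\xi|^N\Lambda_N(t)$ and we use \eqref{h1}. In either case $|v_\xi(t)|\le C|\xi|^{-s}\Lambda_N(t)\|h\|_{s+s_0}$ for every $s$. This bounds $\nabla_\theta V$. With \eqref{Xpt}, it proves \eqref{h2} for $\partial_tV$.

\medskip
\emph{Step 4: construction of $S$.}
Let $\Phi_\xi(t)=\int_t^\infty Y_\xi$. Then $\cD\cdot\Phi_\xi=0$, and so $\cD_j(\Phi_\xi\wedge n)_{ij}=(Y_\xi)_i$. In case (D) we take $S_\xi=\Phi_\xi\wedge n$.

In case (N), let $\Theta_\xi=G_\xi n-\Pi\Phi_\xi(0)$. Clearly $n\cdot\Theta_\xi=0$. Both $i\tau\cdot G_\xi n$ and $i\tau\cdot\Phi_\xi(0)$ equal $-n\cdot Y_\xi(0)$, so $\tau\cdot\Theta_\xi=0$ as well. Let $w_\xi=n+i\tau/|\tau|$ if $\tau\ne0$, and $w_\xi=n$ otherwise. Define
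$$
S_\xi=\Phi_\xi\wedge n+(\Theta_\xi\wedge w_\xi)e^{-|\tau|t}.
$$
We have $\cD e^{-|\tau|t}=|\tau|w_\xi e^{-|\tau|t}$, $|\tau|w_\xi\cdot w_\xi=0$ and $w_\xi\cdot\Theta_\xi=0$. Hence the added term is divergence free. Also
$S_\xi(0)n=\Pi\Phi_\xi(0)+\Theta_\xi=G_\xi n$.

The bounds \eqref{h1} and \eqref{h2} for $S$ follow from those for $X$. Indeed,
$$
(\partial_tS)_\xi=S_\xi'+2\pi i(\xi\cdot n)S_\xi,
$$
we have $e^{-|\tau|t}\le|\xi|^N\Lambda_N(t)$ for $\xi\ne0$, and for $\xi=0$ the added term is constant.
\end{proof}

\section{Estimates of the homogenized data}

Let $V=V^n$ and $X=X^n$ be given by Theorem \ref{thm-half}, and define
\begin{equation}\label{bPhi}
b(n;h)=\int_0^\infty n\cdot\langle X\rangle\,dt,\qquad\Phi(n;h)=\int_0^\infty\langle AX\rangle\,dt.
\end{equation}
By Step 2 above with $\xi=0$, we have $\Pi\langle X\rangle=0$ and $n\cdot\langle AX\rangle=0$. In particular, $n\cdot\Phi=0$. Integrating \eqref{idD} over $\td\times\R_+$ gives
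\begin{equation}\label{meanQ}
\langle n_\ell c_{\ell ki}X_i(\cdot,0)\rangle=\ha_{ki}n_ib-\Phi_k.
\end{equation}
For $x\in\pO$ and $n=n(x)$, the homogenized data are
\begin{equation}\label{hdata}
\overline g_{ij}(x)=\langle g_{ij}(x,\cdot)\rangle+n_i\Phi_j(n;G(x,\cdot)),\qquad
\overline f(x)=\langle f(x,\cdot)\rangle-b(n;f(x,\cdot)).
\end{equation}
Thus $\overline f$ is the limit of $\langle V\rangle$ as $t\to\infty$, and $\overline G_{ij}=\overline g_{ij}-\overline g_{ji}$ satisfies
\begin{equation}\label{Gbar}
\overline Gn=\langle G\rangle n-\Phi.
\end{equation}
In the domains considered in \cite{GM,AKMP,SZ1,Z}, the functions $\overline f$ and $T_{ij}\cdot\nabla\overline g_{ij}$ agree with the ones found there, because the limit of $u_\e$ is unique.

\begin{lemma}\label{lem-n}
For unit vectors $n$ and $\wn$, the same data $h$, and every $s\in\R$,
$$
\|X^n(\cdot,0)-X^{\wn}(\cdot,0)\|_s\le C|n-\wn|\,\|h\|_{s+s_0},
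$$
where $s_0$ depends only on $d$.
\end{lemma}

\begin{proof}
Let $W$ be given by Theorem \ref{thm-half} for $A^*$, the direction $\wn$, the same type of boundary condition, and data $h^*$. Let $X^*=D^{\wn}W$. Integration by parts gives
$$
\aligned
\langle(n\cdot AX^n)\cdot W\rangle\big|_{t=0}&=\iint AX^n\cdot D^nW,\\
\langle V^n\cdot(\wn\cdot A^*X^*)\rangle\big|_{t=0}&=\iint AD^{\wn}V^n\cdot X^*.
\endaligned
$$
There are no terms at infinity, since $V^n$ and $W$ are bounded while $X^n$ and $X^*$ tend to zero. As $D^n-D^{\wn}=(\wn-n)\partial_t$, the two right sides differ by at most
$$
C|n-\wn|\int_0^\infty\big(\|X^n\|_s\|\partial_tW\|_{-s}+\|\partial_tV^n\|_s\|X^*\|_{-s}\big)\,dt.
$$
We bound this by Theorem \ref{thm-half} and subtract the corresponding identity for $n=\wn$. At $t=0$ we obtain
\begin{equation}\label{green}
\aligned
&\big|\langle(n\cdot AX^n-\wn\cdot AX^{\wn})\cdot W\rangle-\langle(V^n-V^{\wn})\cdot(\wn\cdot A^*X^*)\rangle\big|\\
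&\qquad\qquad\le C|n-\wn|\,\|h\|_{s+s_0}\|h^*\|_{-s+s_0}.
\endaligned
\end{equation}

We claim that, at $t=0$, both $n\cdot AX^n$ and $\Pi X^n$ satisfy the estimate of the lemma. In case (D), this is clear for $\Pi X^n=\Pi\nabla f$. For $n\cdot AX^n$ it follows from \eqref{green} by duality, since $V^n=V^{\wn}$ and $W=h^*$ is arbitrary.

In case (N), the claim is clear for $n\cdot AX^n=n\cdot\dv G$, and this controls the first term in \eqref{green}. For any smooth $\phi$ and any $i,j$, we can choose $h^*$ with $\|h^*\|_{-s+s_0}\le C\|\phi\|_{-s+s_0}$ so that $\wn\cdot A^*X^*=(\wn_ie_j-\wn_je_i)\cdot\nabla\phi$. Duality then gives the required bound for $(\wn_ie_j-\wn_je_i)\cdot\nabla_\theta(V^n-V^{\wn})$. Since $(\Pi X^n)_j=n_i(n_ie_j-n_je_i)\cdot\nabla_\theta V^n$, the claim follows from \eqref{h1}.

Finally, $X=\Pi X+n\otimes a_n^{-1}(n\cdot AX-n\cdot A\Pi X)$, and the coefficients in this formula are smooth in $(n,\theta)$.
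\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm2}]
Let $M_k$ denote the left side of \eqref{meanQ}. By \eqref{h1} and Lemma \ref{lem-n} with $s=-s_0$, it is a bounded Lipschitz function of $n$, with norm at most $C\|h\|_0$. The same is then true of $b=\ha_n^{-1}n_kM_k$ and $\Phi_k=\ha_{ki}n_ib-M_k$. Since these are linear in $h$, we obtain \eqref{Lipg} and its analogue for $\overline f$.

For the example, let $\Omega=B(0,1)$, $m=1$ and
$$
A=(1+\beta a)I,\qquad a(\theta)=\cos2\pi\theta_d.
$$
Take $f=\sin2\pi\theta_d$ in case (D). In case (N), take $g_{1d}=\sin2\pi\theta_d$ and all other $g_{ij}=0$. Let $X_\beta$ be the corresponding field and $P_\beta(n)=\int_0^\infty\langle aX_\beta\rangle\,dt$. The relations $\Pi\langle X\rangle=0$ and $n\cdot\langle AX\rangle=0$ give
$$
\overline f=\beta\,n\cdot P_\beta\quad\text{in case (D)},\qquad\Phi=\beta\,\Pi P_\beta\quad\text{in case (N)}.
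$$

For complex $\beta$ with $|\beta|\le1/2$, the equation is a real system with $m=2$ that satisfies our assumptions uniformly in $\beta$. Hence $\overline f$ and $\Phi$ are uniformly Lipschitz in $n$. By \eqref{var}, $X_\beta$ is a holomorphic function of $\beta$ with values in $L^2$. By \eqref{h2} and Vitali's theorem, $P_\beta(n)$ is holomorphic as well. Cauchy's estimates, applied to difference quotients in $n$, show that for $|\beta|\le1/4$,
\begin{equation}\label{pert}
\overline f=\beta\,n\cdot P_0+O(\beta^2),\qquad\Phi=\beta\,\Pi P_0+O(\beta^2)\qquad\text{in }W^{1,\infty}(\pO).
\end{equation}

Write $n=(n',n_d)$, $n'\ne0$, and $\mathcal E=e^{2\pi i(\theta_d+tn_d)-2\pi|n'|t}$. For $\beta=0$ we have $V=\operatorname{Im}\mathcal E$ in case (D) and $V=(n_1/|n'|)\operatorname{Re}\mathcal E$ in case (N). Moreover,
$$
D\mathcal E=2\pi(i\Pi e_d+|n'|n)\mathcal E,\qquad\int_0^\infty\langle a\mathcal E\rangle\,dt=\frac{|n'|+in_d}{4\pi}.
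$$
Therefore
$$
n\cdot P_0=\tfrac12|n'|n_d\quad\text{in case (D)},\qquad\Pi P_0=-\frac{n_1n_d}{2|n'|}\,\Pi e_d\quad\text{in case (N)}.
$$
On the unit sphere $n(x)=x$. By \eqref{pert}, $\overline f$ is not differentiable at $e_d$ when $\beta>0$ is small. By \eqref{parts} and \eqref{Gbar}, almost everywhere near $e_d$,
$$
T_{ij}\cdot\nabla\overline g_{ij}=\dv_{\pO}\Phi=\beta\,\frac{(d-1)x_1}{2|x'|}+O(\beta|x'|)+O(\beta^2).
$$
For small $\beta>0$ this function has no continuous representative.
\end{proof}

\section{Approximation of the gradient on the boundary}

In this section $u_\e$ solves \eqref{DP}, or \eqref{NP} with $g_0=0$. We refer to these as cases (D) and (N). We apply Theorem \ref{thm-half} to the data $h(x,\cdot)$, where $h=f$ or $G$. By linearity, the resulting functions $V(x,\theta,t)$, $S(x,\theta,t)$ and $X(x,\theta,t)$ are smooth in $x$, and their $x$-derivatives obey the same bounds. For $x\in\pO$ set
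\begin{equation}\label{calG}
\mathcal G(x,\theta)=X^{n(x)}(x,\theta,0).
\end{equation}
By Lemma \ref{lem-n}, $x\mapsto\mathcal G(x,\cdot)$ is Lipschitz from $\pO$ to $H^s(\td)$ for every $s$.

Call a smooth pair $(\widetilde u,\widetilde S)$ on $\overline\Omega$, with $\widetilde S$ skew, \emph{admissible} if on $\pO$ it satisfies $\widetilde u=f(x,x/\e)$ in case (D), or $\widetilde Sn=G(x,x/\e)n$ in case (N). By \eqref{parts}, $w=u_\e-\widetilde u$ then satisfies \eqref{weakE} with
\begin{equation}\label{E}
E=\dv\widetilde S-A(x/\e)\nabla\widetilde u.
\end{equation}

\begin{lemma}\label{lem-grad}
For $x\in\overline\Omega$ we have $|\nabla u_\e(x)|\le C(\e+\delta(x))^{-1}$.
\end{lemma}

\begin{proof}
Let $(u^\flat,S^\flat)$ be $(\zeta(\delta/\e)f(x,x/\e),0)$ in case (D) and $(0,\zeta(\delta/\e)G(x,x/\e))$ in case (N). This pair is admissible. Its field \eqref{E} satisfies
\begin{equation}\label{Eflat}
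|E^\flat|+\e|\nabla E^\flat|\le C\e^{-1}\mathbf 1_{\{\delta\le\e\}},
\end{equation}
and $\nabla u^\flat$ obeys the same bound. Apply Lemma \ref{lem-pt}.
\end{proof}

\begin{theorem}\label{thm-bd}
Let $N>d$ and $x_0\in\pO$. With $\Pi=I-n(x_0)\otimes n(x_0)$, let
$$
\mathcal K=\mathcal K_{\e,N}(x_0)=\sum_{\xi\in\Z^d\setminus\{0\}}\frac{|\xi|^{-N}}{\sqrt\e+|\Pi\xi|}.
$$
Then
\begin{equation}\label{bd}
|\e\nabla u_\e(x_0)-\mathcal G(x_0,x_0/\e)|\le C\e\big(\ln(2/\e)\big)^3\mathcal K.
\end{equation}
\end{theorem}

\begin{proof}
Note that $1/2\le\mathcal K\le C\e^{-1/2}$. Put $r=r_0/\mathcal K$, where $r_0$ is so small that $\delta$ is the distance function within distance $4r_0$ of $\pO$. By Lemma \ref{lem-grad} we may assume that $\e$ is small, so that $r\ge2\e$.

Let $n_0=n(x_0)$, and extend the normal to $\overline\Omega$ by $n=-\nabla\delta$. Then $|n(x)-n_0|\le C|x-x_0|$. Let $V$, $S$ and $X$ correspond to the fixed direction $n_0$, and define
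$$
u^\sharp(x)=V\Big(x,\frac x\e,\frac{\delta(x)}\e\Big),\qquad
S^\sharp(x)=S\Big(x,\frac x\e,\frac{\delta(x)}\e\Big)+\zeta\Big(\frac{\delta(x)}{\e}\Big)R(x).
$$
In case (D) we take $R=0$. In case (N) we take
$$
R=(Bn)\wedge n,\qquad B(x)=G(x,x/\e)-S(x,x/\e,0).
$$
Since $B$ is skew, $Rn=Bn$ on $\pO$. Thus $(u^\sharp,S^\sharp)$ is admissible in both cases. Since $Bn_0=0$, we also have
$$
|R|+\e|\nabla R|+\e^2|\nabla^2R|\le C(\e+|x-x_0|).
$$

The chain rule gives
\begin{equation}\label{chain}
\nabla u^\sharp=\e^{-1}X+\e^{-1}(n_0-n(x))\,\partial_tV+\nabla_xV,
\end{equation}
and there is a similar formula for $\dv S^\sharp$. The leading terms cancel in \eqref{E}, because $AX=\Dv S$. Hence, by Theorem \ref{thm-half},
$$
|E^\sharp(x)|\le C+C\e^{-1}|x-x_0|\,\Lambda_{2N}(\delta(x)/\e)\qquad\text{in }\Omega,
$$
and $|E^\sharp|+\e|\nabla E^\sharp|\le C$ in $B(x_0,2\e)\cap\Omega$.

Choose $\eta\in C_0^\infty(B(x_0,2r))$ with $0\le\eta\le1$, $\eta=1$ on $B(x_0,r)$ and $|\nabla\eta|\le C/r$. The pair $\eta(u^\sharp,S^\sharp)+(1-\eta)(u^\flat,S^\flat)$ is admissible. All four functions are bounded, so the field of this pair satisfies
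$$
|E|\le\eta|E^\sharp|+(1-\eta)|E^\flat|+C|\nabla\eta|.
$$
By \eqref{Eflat}, the last two terms contribute at most $C/r$ to the integral in Lemma \ref{lem-pt}. For the first term we integrate over the level sets of $\delta$. On each of them, the integral of $(\e+|x-x_0|)^{1-d}$ is at most $C\ln(2/\e)$. Using \eqref{chain} at $x_0$, we arrive at
\begin{equation}\label{bd1}
|\nabla u_\e(x_0)-\e^{-1}\mathcal G(x_0,x_0/\e)|\le\frac Cr+C\ln(2/\e)\Big\{1+\int_0^{2r/\e}\Lambda_{2N}(t)\,dt\Big\}.
\end{equation}

The integral in \eqref{bd1} is bounded by
$$
C\big(\ln(2/\e)\big)^2+C\sum_{\xi\ne0}|\xi|^{-2N}\min\Big\{\frac r\e,\frac1{|\Pi\xi|}\Big\}.
$$
Each term of this sum is at most a constant times the corresponding term of $\mathcal K$. This is clear if $|\Pi\xi|\ge\sqrt\e$. If $|\Pi\xi|<\sqrt\e$, then $\mathcal K\ge|\xi|^{-N}/(2\sqrt\e)$, and hence $r/\e\le C|\xi|^N/\sqrt\e$. Since $1/r=\mathcal K/r_0$, estimate \eqref{bd} follows.
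\end{proof}

\section{Harmonic extensions of plane waves}

Let $1<p<\infty$, $p'=p/(p-1)$ and $|\lambda|\ge1$. For $z\in W^{2,p'}(\Omega)\cap W_0^{1,p'}(\Omega)$, Green's formula reads
$\int_\Omega H_\lambda\Delta z=\int_{\pO}\psi_\lambda\,\partial z/\partial n$.
On this space, $\Delta$ is an isomorphism onto $L^{p'}(\Omega)$, and the normal derivative is a bounded map onto $W^{1/p,p'}(\pO)$. Therefore
\begin{equation}\label{dual}
\cH_p(\lambda)\approx\sup\Big\{\Big|\int_{\pO}\psi_\lambda\,\phi\,d\sigma\Big|:\ \|\phi\|_{W^{1/p,p'}(\pO)}\le1\Big\}.
\end{equation}

For $y\in\pO$ and $\Pi=I-n(y)\otimes n(y)$, define the local thickness of the boundary layer by
$$
r_\lambda(y)=\big(|\lambda|^{1/2}+|\Pi\lambda|\big)^{-1}.
$$
Let $k(x,y)=\delta(x)|x-y|^{-d}$ and $\mathcal P\phi(x)=\int_{\pO}k(x,y)\phi(y)\,d\sigma(y)$. Note that $\mathcal P1\le C$. We use the classical bound
$$
|P(x,y)|+|x-y|\,|\nabla_yP(x,y)|\le Ck(x,y)
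$$
for the Poisson kernel $P$ of the Laplacian. Oscillatory integrals against $P$ were used for this purpose in \cite{ASS}.

\begin{lemma}\label{lem-H}
In every bounded smooth domain,
\begin{equation}\label{H}
c\int_{\pO}r_\lambda\,d\sigma\le\cH_p(\lambda)^p\le C\int_{\pO}r_\lambda\,d\sigma+C\big\|\mathcal P(|\lambda|r_\lambda^2)\big\|^p_{L^p(\Omega)}.
\end{equation}
\end{lemma}

\begin{proof}
For $x_0,y\in\pO$ we have $|n(x_0)\cdot(y-x_0)|\le C|y-x_0|^2$. It follows that
$$
|\psi_\lambda(y)-\psi_\lambda(x_0)|\le C\big(|y-x_0|/r_\lambda(x_0)\big)^{1/2}.
$$
The Poisson formula then gives $|H_\lambda(x_0-tn(x_0))-\psi_\lambda(x_0)|\le C(t/r_\lambda(x_0))^{1/2}$ for small $t$. Thus $|H_\lambda(x_0-tn(x_0))|\ge1/2$ for $0<t<c\,r_\lambda(x_0)$. This proves the lower bound.

For the upper bound, fix $x\in\Omega$. As functions of $y\in\pO$, let
$$
W=|\Pi\lambda|^2+|\lambda|+|x-y|^{-2},\qquad v=\frac{\Pi\lambda}{2\pi iW}.
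$$
The field $v$ is tangential, and
$\psi_\lambda=v\cdot\nabla\psi_\lambda+(|\lambda|+|x-y|^{-2})W^{-1}\psi_\lambda$. Moreover,
$$
|v|\le W^{-1/2},\qquad|\nabla_{\pO}v|\le C|\lambda|W^{-1}+C|x-y|^{-1}W^{-1/2}.
$$
One integration by parts in the Poisson formula gives
$$
|H_\lambda(x)|\le C\int_{\pO}k(x,y)\Big\{\frac{r_\lambda(y)}{r_\lambda(y)+|x-y|}+|\lambda|r_\lambda(y)^2\Big\}\,d\sigma(y).
$$
For the first term we use H\"older's inequality, the bound $\mathcal P1\le C$, and
$$
\int_\Omega k(x,y)\Big(\frac{r}{r+|x-y|}\Big)^p\,dx\le C\int_0^\infty\Big(\frac r{r+t}\Big)^p\,dt\le Cr.\qedhere
$$
\end{proof}

\begin{lemma}\label{lem-convex}
If $\Omega$ is strictly convex, then $\cH_p(\lambda)\le C\omega_p(1/|\lambda|)$. Moreover, $\cH_p(e_1/\e)\ge c\,\omega_p(\e)$ for small $\e$.
\end{lemma}

\begin{proof}
Let $s(x)$ be the distance from $x$ to the two points of $\pO$ where $n=\pm\lambda/|\lambda|$. The Gauss map is a diffeomorphism, so $|\Pi\lambda|\approx|\lambda|s$ on $\pO$. Hence
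\begin{equation}\label{intr}
\int_{\pO}r_\lambda\,d\sigma\approx|\lambda|^{-1}\ \text{ if }d\ge3,\qquad
\int_{\pO}r_\lambda\,d\sigma\approx|\lambda|^{-1}\ln(2|\lambda|)\ \text{ if }d=2.
\end{equation}
With $R_j=2^j|\lambda|^{-1/2}$ we also have
$$
|\lambda|r_\lambda^2\le\frac{C}{1+|\lambda|s^2}\le C\sum_{j\ge0,\ R_j\le C}4^{-j}\,\mathbf 1_{\{s\le R_j\}}.
$$
Now $\mathcal P\mathbf 1_{\{s\le R\}}(x)\le C\big(R/(R+s(x))\big)^{d-1}$. If $d\ge3$, or if $d=2$ and $p>2$, the $L^p(\Omega)$ norm of this function is at most $CR^{2/p}$. If $d=2$, the norm is at most $CR(\ln(2+1/R))^{1/2}$ for $p=2$, and at most $CR$ for $p<2$. Since $2/p<2$, we may sum over $j$. This gives $\|\mathcal P(|\lambda|r_\lambda^2)\|_{L^p}\le C\omega_p(1/|\lambda|)$, and the upper bound follows from Lemma \ref{lem-H}.

The lower bound follows from \eqref{H} and \eqref{intr}, except when $d=2$ and $p<2$. In that case, take in \eqref{dual} a fixed bump function $\phi$ around the point where $n=e_1$. By stationary phase, $|\int_{\pO}\psi_{e_1/\e}\,\phi\,d\sigma|\ge c\,\e^{1/2}$ for small $\e$.
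\end{proof}

\begin{lemma}\label{lem-type}
If $\Omega$ is of type $k$, then $\cH_2(\lambda)^2\le C|\lambda|^{-2/k}\ln(2|\lambda|)$.
\end{lemma}

\begin{proof}
By \eqref{dual} and a partition of unity, it suffices to bound the norm in $H^{-1/2}(\R^{d-1})$ of
$$
U(x')=a(x')\,e^{2\pi i(\lambda'\cdot x'+\lambda_d\phi(x'))}.
$$
Here $a$ is a smooth cut-off supported in a small cube, and $\pO$ is locally the graph of $\phi$. After a rotation we may assume that, on this cube, $|\nabla\phi|\le1/4$ and $|\partial_1^\ell\phi|\ge c$ for some $2\le\ell\le k$.

Suppose that $|\lambda_d|\ge|\lambda|/2$. By van der Corput's lemma \cite[Chapter VIII]{St}, the Fourier transform of $U$ in $x_1$ is bounded by $C|\lambda|^{-1/k}$, uniformly in the frequency $\eta_1$ and in the other variables. We use this for $|\eta_1|\le|\lambda|$, and Plancherel's theorem for $|\eta_1|>|\lambda|$. Since $(1+|\eta|)^{-1}\le(1+|\eta_1|)^{-1}$,
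$$
\|U\|_{H^{-1/2}}^2\le C|\lambda|^{-2/k}\int_{|\eta_1|\le|\lambda|}\frac{d\eta_1}{1+|\eta_1|}+C|\lambda|^{-1}.
$$
If $|\lambda_d|<|\lambda|/2$, repeated integration by parts gives $|\widehat U(\eta)|\le C|\lambda|^{-d}$ for $|\eta|\le|\lambda|/4$. In that case $\|U\|^2_{H^{-1/2}}\le C|\lambda|^{-1}$.
\end{proof}

\section{Proof of Theorems \ref{thm1}, \ref{thm3} and \ref{thm4}}

\begin{proof}[\bf Proof of Theorem \ref{thm3}]
Let $\mathcal R$ denote the sum in \eqref{transfer}. Since $r_\lambda\ge1/(2|\lambda|)$, Lemma \ref{lem-H} gives
\begin{equation}\label{R}
\e^{1/p}\le C\cH_p(e_1/\e)\le C\mathcal R.
\end{equation}

\emph{Step 1: bounds for the gradient.}
We claim that
\begin{equation}\label{claim}
\|\e\nabla u_\e\|_{L^p(\Omega)}+\|\e\nabla u_\e-\mathcal G(x,x/\e)\|_{L^p(\pO)}\le C\mathcal R.
\end{equation}
In the Neumann case, assume first that $g_0=0$. The first term is at most $C\e^{1/p}$ by Lemma \ref{lem-grad}. For the second term, note that $\e/(\sqrt\e+|\Pi\xi|)\le|\xi|^{1/2}r_{\xi/\e}$ and $r_{\xi/\e}\le\sqrt\e$. By Lemma \ref{lem-H},
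$$
\|r_{\xi/\e}\|^p_{L^p(\pO)}\le\e^{(p-1)/2}\int_{\pO}r_{\xi/\e}\,d\sigma\le C\e^{(p-1)/2}\,\cH_p(\xi/\e)^p.
$$
Theorem \ref{thm-bd}, with $N+1$ in place of $N$, therefore bounds the second term by
$$
C\e^{\frac{p-1}{2p}}\big(\ln(2/\e)\big)^3\mathcal R\le C\mathcal R.
$$

It remains to add the solution with Neumann data $g_0(x,x/\e)-\gamma_\e$. It satisfies \eqref{weakE} with $E=\nabla H$, where $H$ is the harmonic function with the same Neumann data. Fix $0<\alpha<1-1/p$. The Schauder estimate gives $\|E\|_{C^\alpha(\overline\Omega)}\le C\e^{-\alpha}$. By Lemma \ref{lem-pt}, this solution contributes at most $C\e^{1-\alpha}\ln(2/\e)\le C\e^{1/p}$ to \eqref{claim}.

\medskip
\emph{Step 2: duality.}
Let $F\in C^\infty(\overline\Omega;\R^m)$ with $\|F\|_{L^{p'}(\Omega)}\le1$. In the Neumann case assume also that $\int_\Omega F=0$; this is enough because $\int_\Omega(u_\e-u_0)=0$. Let $w$ solve $\cL_0^*(w)=F$. In case (D) we require $w=0$ on $\pO$. In case (N) we require $\partial w/\partial\nu_0^*=0$ on $\pO$ and $\int_{\pO}w=0$. By the classical estimates \cite{ADN} and the trace theorem,
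\begin{equation}\label{w}
\|w\|_{W^{2,p'}(\Omega)}+\|w\|_{W^{1/p,p'}(\pO)}+\|\nabla w\|_{W^{1/p,p'}(\pO)}\le C.
\end{equation}

Let $Q^\e_{\ell k}=\e\,c_{\ell ki}(x/\e)\,\partial_iu_\e$. After rescaling, Lemma \ref{lem-id} reads
$(\hA\nabla u_\e-A(x/\e)\nabla u_\e)_k=\partial_\ell Q^\e_{\ell k}$. Hence
$$
\aligned
\int_\Omega u_\e\cdot F={}&\int_\Omega A(x/\e)\nabla u_\e\cdot\nabla w-\int_{\pO}u_\e\cdot\frac{\partial w}{\partial\nu_0^*}\\
&+\int_{\pO}n_\ell Q^\e_{\ell k}\cdot\partial_kw-\int_\Omega Q^\e_{\ell k}\cdot\partial_\ell\partial_kw.
\endaligned
$$
In case (D) the first term on the right vanishes. In case (N) the second term vanishes, and the first is evaluated by \eqref{parts}. Define
$$
\Xi_k(x,\theta)=n_\ell c_{\ell ki}(\theta)\mathcal G_i(x,\theta)+
\begin{cases}-\ha_{ki}n_if(x,\theta)&\text{in case (D)},\\ (G(x,\theta)n)_k&\text{in case (N)},\end{cases}
$$
and put $g_0=0$ in case (D). By \eqref{claim} and \eqref{w},
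\begin{equation}\label{ue}
\int_\Omega u_\e\cdot F=\int_{\pO}\big\{\Xi(x,x/\e)\cdot\nabla w+g_0(x,x/\e)\cdot w\big\}\,d\sigma+O(\mathcal R).
\end{equation}

By \eqref{meanQ}, the first part of $\Xi$ contributes $b\cdot\partial w/\partial\nu_0^*-\Phi\cdot\nabla w$ to $\langle\Xi\rangle\cdot\nabla w$. In case (N) we have $\partial w/\partial\nu_0^*=0$. In case (D) we have $\Phi\cdot\nabla w=0$, because $\Phi$ is tangential. By \eqref{hdata} and \eqref{Gbar}, $\langle\Xi\rangle\cdot\nabla w$ thus equals $\overline Gn\cdot\nabla w$ in case (N) and $-\overline f\cdot\partial w/\partial\nu_0^*$ in case (D). In both cases,
\begin{equation}\label{u0}
\int_\Omega u_0\cdot F=\int_{\pO}\big\{\langle\Xi\rangle\cdot\nabla w+\langle g_0\rangle\cdot w\big\}\,d\sigma.
\end{equation}

Subtracting \eqref{u0} from \eqref{ue} and expanding in Fourier series in $\theta$, we get
$$
\int_\Omega(u_\e-u_0)\cdot F=\sum_{\xi\ne0}\int_{\pO}\psi_{\xi/\e}\big\{\Xi_\xi\cdot\nabla w+(g_0)_\xi\cdot w\big\}\,d\sigma+O(\mathcal R).
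$$
The map $x\mapsto\mathcal G(x,\cdot)$ is Lipschitz into every $H^s(\td)$. Hence the coefficients $\Xi_\xi$ and $(g_0)_\xi$ have norm at most $C|\xi|^{-N}$ in $W^{1,\infty}(\pO)$. Lipschitz functions are multipliers of $W^{1/p,p'}(\pO)$. By \eqref{dual} and \eqref{w}, the sum is therefore $O(\mathcal R)$. This proves \eqref{transfer}.

\medskip
\emph{Step 3: the lower bound.}
Let $A=I$ and $\lambda=\xi/\e$. We use complex data, which amounts to taking pairs of real equations. Since $\langle X\rangle=\langle AX\rangle$ is both normal and tangential, $b=0$ and $\Phi=0$. Thus $u_0=0$ whenever the data have mean zero in $y$. In case (D), take $f=e^{2\pi i\xi\cdot y}$. Then $u_\e=H_\lambda$.

In case (N), we use one equation for each pair $i\ne j$ and each $a(x)\in\{1,x_j\}$. Its only nonzero datum is $g_{ij}=a(x)e^{2\pi i\xi\cdot y}$. Let $u_\e$ be the solution of the resulting decoupled system and $M=\|u_\e\|_{L^p(\Omega)}$. Let $\|\cdot\|_*$ be the norm dual to that of $W^{1+1/p,p'}(\pO)$. Every $\phi\in W^{1+1/p,p'}(\pO)$ has a bounded extension $z\in W^{2,p'}(\Omega)$ with $\partial z/\partial n=0$, and
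$\int_{\pO}\phi\,\partial u_\e/\partial n=-\int_\Omega u_\e\Delta z$. Consequently, with no summation over $i$ and $j$,
$$
\|T_{ij}\cdot\nabla\psi_\lambda\|_*+\|T_{ij}\cdot\nabla(x_j\psi_\lambda)\|_*\le CM.
$$
Since $n_i\psi_\lambda=T_{ij}\cdot\nabla(x_j\psi_\lambda)-x_jT_{ij}\cdot\nabla\psi_\lambda$ and $\psi_\lambda=\sum_in_i^2\psi_\lambda$, we also have $\|\psi_\lambda\|_*\le CM$.

Given $\phi\in W^{1/p,p'}(\pO)$, let $\varphi=(1-\Delta_{\pO})^{-1}\phi\in W^{2+1/p,p'}(\pO)$. Then
$$
\int_{\pO}\psi_\lambda\phi=\int_{\pO}\psi_\lambda\varphi+\frac12\sum_{i,j}\int_{\pO}(T_{ij}\cdot\nabla\psi_\lambda)(T_{ij}\cdot\nabla\varphi),
$$
and the right side is bounded by $CM\|\phi\|_{W^{1/p,p'}(\pO)}$. By \eqref{dual}, $\cH_p(\lambda)\le CM$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm1}]
Combine Theorem \ref{thm3} with Lemma \ref{lem-convex}, noting that $\omega_p(\e/|\xi|)\le C\omega_p(\e)$. For the lower bound take $\xi=e_1$.
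\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm4}]
Estimate \eqref{type} follows from Theorem \ref{thm3} and Lemma \ref{lem-type}. Suppose now that the points with rational normal form a null set. Fix $\xi\ne0$ and let $\lambda=\xi/\e$. Then $r_\lambda$ and $|\lambda|r_\lambda^2$ are bounded by $1$ and tend to zero almost everywhere on $\pO$. Since $\mathcal P$ is bounded from $L^p(\pO)$ to $L^p(\Omega)$, Lemma \ref{lem-H} gives $\cH_p(\xi/\e)\to0$. As $\cH_p\le C$, we conclude by dominated convergence in \eqref{transfer}.
\end{proof}

\begin{remark}\label{rem-type}
Estimate \eqref{type} is attained whenever $\pO$ contains a neighborhood of the origin in the cylinder $x_d=x_1^k$. Let $a$ be a cut-off equal to $1$ near $0$, and let
$$
I(\eta)=\int_\R a(t)\,e^{2\pi i(t^k/\e-\eta t)}\,dt.
$$
Rescaling $t$ by $\e^{1/k}$ and integrating by parts for large $|t|$, we see that $\e^{-1/k}I(0)\to\int_\R e^{2\pi it^k}dt\ne0$ and that $|I'(\eta)|\le C\e^{2/k}$ for $|\eta|\le\e^{-1/k}$. Hence $|I(\eta)|\ge c\,\e^{1/k}$ for $|\eta|\le c\,\e^{-1/k}$ and small $\e$. Integrating $|I|^2$ against $(1+|\eta|)^{-1}$ gives $\cH_2(e_d/\e)^2\ge c\,\e^{2/k}\ln(2/\e)$. The second part of Theorem \ref{thm3} now applies.
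\end{remark}

\begin{remark}
Section 9 of \cite{SZ1} treats the Neumann problem with smooth non-oscillating data in a strictly convex domain, $d\ge3$. It shows that the $L^2$ norm of $u_\e-u_0-\e\chi(x/\e)\nabla u_0-\e v^{bl}$, where $v^{bl}$ is the homogenized boundary layer term, is at most $C\e^{3/2}$ plus $\e$ times the homogenization error of a problem of the form \eqref{NP}. Theorem \ref{thm1} therefore improves the rate $O(\e^{3/2-\sigma})$ obtained there to $O(\e^{3/2})$.
\end{remark}

\end{document}
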